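# A Killip–Simon theorem for every exponent $p\ge 1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each real $p\ge1$, we identify the Jacobi matrices with essential spectrum $[-2,2]$ that have a finite Szegő integral with weight $(4-x^2)^{p-3/2}$ and a finite eigenvalue sum with power $p-\frac12$. Their parameters differ from the free ones by an element of $\ell^p\cap\dot H^{p-2}$ if $p\ge2$, and of $\ell^p+\dot H^{p-2}$ if $p\le2$. The case $p=2$ is the theorem of Killip and Simon. For $p<1$, no linear space gives such a description.

## 1. Introduction

Our subject is the half-line Jacobi matrix
$$(J\psi)_n=a_{n-1}\psi_{n-1}+b_n\psi_n+a_n\psi_{n+1},\qquad n\ge1,\quad\psi_0=0,$$
with bounded real parameters and $a_n>0$. Let $d\mu=f(x)\,dx+d\mu_{\rm sing}$ be the spectral measure of $\delta_1$, and let $E_j$ be the eigenvalues outside $[-2,2]$. The free matrix $J_0$ has $a_n\equiv1$ and $b_n\equiv0$.

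Killip and Simon [KS] characterized the Hilbert–Schmidt perturbations of $J_0$ by an integral of $\log f$ and a sum over the $E_j$. These quantities belong to a one-parameter family, and we find the condition on $J$ that matches each member of it.

Sequences indexed by $n\ge1$ are extended by zero to $\mathbb Z$. Put $(Sv)_n=v_{n+1}$ and $\nabla=S-1$. For $\gamma\ge0$, let $|\nabla|^\gamma$ be the Fourier multiplier with symbol $|2\sin(\xi/2)|^\gamma$; it is convolution with a summable kernel. Define
$$X_p=\begin{cases}\{v\in\ell^p:\ |\nabla|^{p-2}v\in\ell^2\},&p\ge2,\\ \ell^p+|\nabla|^{2-p}\ell^2,&1\le p\le2.\end{cases}$$

**Theorem 1.** *Let $1\le p<\infty$. The sequences $a_n-1$ and $b_n$ both lie in $X_p$ if and only if the following three conditions hold.*

(0) (Blumenthal–Weyl criterion) $\sigma_{\rm ess}(J)=[-2,2]$.

(1) (Szegő condition of order $p$)
$$\int_{-2}^2\log f(x)\,(4-x^2)^{p-3/2}\,dx>-\infty .$$

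(2) (Lieb–Thirring bound of order $p$)
$$\sum_j(|E_j|-2)^{p-1/2}<\infty .$$

*Remarks.* 1. Since $X_2=\ell^2$, the case $p=2$ is Theorem 1 of [KS]. As there, neither direction has an a priori hypothesis, and the singular part of $\mu$ is unrestricted.

2. For integer $p\ge2$, $v\in X_p$ means $v\in\ell^p$ and $\nabla^{p-2}v\in\ell^2$. Thus $p=3$ characterizes the $\ell^3$ perturbations of square-summable variation.

3. For $p=1$, (1) is the classical Szegő condition and $X_1=\ell^1+\nabla\ell^2$. Sufficiency of $\ell^1$ is Nevai's conjecture, proved in [KS], and sufficiency of $X_1$ is due to Damanik, Hundertmark and Simon [DHS]. Theorem 1 supplies the converse.

4. For $1<p<2$ we have $\ell^p\subset X_p$. So $\ell^p$ perturbations obey (1), which interpolates between Theorems 1 and 2 of [KS].

The closest earlier result is that of Kupin [K1], who proved the case $p=4$ for compact perturbations of $J_0$. Related higher-order results are in [LNS], [K2]. Nazarov, Peherstorfer, Volberg and Yuditskii [NPVY] proved a sum rule for every weight $A(x)\sqrt{4-x^2}$ with $A$ a nonnegative polynomial. This includes even integers $p$, but the coefficient side is a series of traces that is not in general identified with a norm condition. The extensions to periodic and finite gap backgrounds [DKS], [Yu] and to operator entries [M] concern square-summable perturbations. On the unit circle, where there are no eigenvalues to control, a single critical point of integer order is treated in [Y1], [P]. With several critical points, the conjectured linear criteria are false [L], [Y2].

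Conditions (1) and (2) make sense for all $p>\frac12$, while for $p\le\frac12$ even $J_0$ violates (1). The range in Theorem 1 is nevertheless optimal.

**Theorem 2.** *Let $\frac12<p<1$. There is a $J$ obeying* (0)–(2) *such that $J_0+2(J-J_0)$ is a Jacobi matrix violating* (2). *In particular, no linear space can play the role of $X_p$.*

We do not describe the nonlinear class that occurs for $p<1$, and we do not treat weights that vanish inside $(-2,2)$.

The proof in [KS] rests on an identity whose terms are all positive. For odd $p$, the polynomial sum rule has eigenvalue terms of the wrong sign, and for noninteger $p$ there is no polynomial sum rule. We replace the identity by two-sided inequalities. The spectral data define a positive measure whose mass is the Killip–Simon functional. We split this mass smoothly at distance $\kappa^2$ from $\pm2$ and integrate over $\kappa$. Integration of perturbation determinants over scales is an idea from the work of Killip, Vişan and Zhang [KVZ] and of Koch and Tataru [KT] on conservation laws. There are three further tools.

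(a) A pointwise Green's function bound, valid in the presence of eigenvalues. It shows that entries much larger than $\kappa^2$ contribute mainly to the mass away from $\pm2$, which gives the $\ell^p$ condition.

(b) The fact that a nonnegative function with bounded second derivative has a small first derivative wherever it is small. This replaces explicit computation of sum rules.

(c) For $p<2$, an inverse Lieb–Thirring bound and a Riccati substitution, in the spirit of Damanik–Killip [DK] and Damanik–Remling [DR].

Section 2 reduces the problem to finitely supported perturbations. Section 3 provides tool (a), and Section 4 estimates the polynomial sum rules. Theorem 1 is proved for $p>2$ in Section 5, and for $p<2$ in Sections 6 and 7. Section 8 proves Theorem 2.

## 2. Whole-line sum rules and reduction to finite range

For a sequence $u_n=(b_n,\alpha_n)\in\mathbb R^2$, $n\in\mathbb Z$, let $W=W(u)$ be the whole-line Jacobi matrix with parameters $b_n$ and $a_n=1+\alpha_n>0$. Put $W_0=W(0)$ and $\hat u=W-W_0$. Let $\mathcal U$ be the set of finitely supported $u$ with $\|u\|_\infty\le\frac12$. For these, the spectrum lies in $[-4,4]$. We write
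$$y=4-x^2,\qquad s=\sqrt{\zeta^2-4}\sim\zeta,\qquad z=\tfrac12(\zeta-s),\qquad G=(\zeta-W)^{-1},$$
and also use $y$ for $4-\zeta^2$. The notation $A\asymp B$ means $C^{-1}B\le A\le CB$. In estimates on $\mathcal U$, constants depend only on $p$ and on the integer $m$ introduced in Section 3.

Let $M_n^\pm(\zeta)$ be the analogue of $G_{nn}$ for the restriction of $W$ to $\{k:\pm(k-n)\ge0\}$. Schur complements give
$$\frac1{M_n^+}=\zeta-b_n-a_n^2M_{n+1}^+,\qquad \frac1{M_n^-}=\zeta-b_n-a_{n-1}^2M_{n-1}^-,\qquad \frac1{G_{nn}}=\frac1{M_n^-}-a_n^2M_{n+1}^+. \tag{2.1}$$
Taking boundary values from above at a.e. $x\in(-2,2)$, define
$$T_u=4a_{n-1}^2a_n^2\,|G_{nn}|^2\operatorname{Im}M_{n-1}^-\operatorname{Im}M_{n+1}^+. \tag{2.2}$$
By (2.1), this expression and its translate by one both equal $4a_n^2\operatorname{Im}M_n^-\operatorname{Im}M_{n+1}^+\,|1-a_n^2M_n^-M_{n+1}^+|^{-2}$. So $T_u$ does not depend on $n$. Also $T_u\le1$, since $\operatorname{Im}(1/G_{nn})=a_{n-1}^2|\operatorname{Im}M_{n-1}^-|+a_n^2|\operatorname{Im}M_{n+1}^+|$.

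For finitely supported $u$, $T_u$ is the transmission probability [KS, §10]. That is, if $x=2\cos\theta$, the solution equal to $e^{in\theta}$ far to the right equals $Ae^{in\theta}+Be^{-in\theta}$ far to the left, where
$$|A|^2=1+|B|^2=1/T_u. \tag{2.3}$$

Put $\nu_u=\frac1{2\pi}\log(1/T_u)$ on $(-2,2)$. For $|x|>2$, let $\nu_u(x)$ be the number of eigenvalues of $W$ beyond $x$, on the same side of the band. Define
$$d\sigma_u=|y|^{1/2}\nu_u\,dx\ \ge0,\qquad Z_p(u)=\int|y|^{p-2}\,d\sigma_u .$$
This measure is the whole-line version of one used in [NPVY]. The part of $Z_p$ outside $[-2,2]$ is comparable to the sum in (2) for $W$.

Given $J$, let $u_n=(b_n,a_n-1)$ for $n\ge1$, and let $u^N=u1_{[1,N]}$.

**Proposition 2.1.** *Let $p>\frac12$ and $u_n\to0$. If* (1) *and* (2) *hold, then $\sup_NZ_p(u^N)<\infty$. If $\liminf_NZ_p(u^N)<\infty$, then* (1) *and* (2) *hold. Conditions* (1) *and* (2) *are unchanged by deleting the first row and column of $J$.*

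*Proof.* Choose $q<\infty$ so that $y^{p-3/2}\in L^{q'}(-2,2)$. The Cauchy transform of a probability measure on $[-R,R]$ has the form
$$(\zeta+R)^{-1}\exp\int_{-R}^R\frac{\xi(t)\,dt}{\zeta-t},\qquad0\le\xi\le1.$$
By M. Riesz's theorem, $\log|M_n^\pm|$ and $\log|G_{nn}|$ are therefore bounded in $L^q(-2,2)$, uniformly in $n$, for $u$ and all $u^N$. Write $O_q(1)$ for such functions. The last assertion follows from $\operatorname{Im}M_1^+=a_1^2|M_1^+|^2\operatorname{Im}M_2^+$ and interlacing.

On a free half-line $M^\pm=z$. Hence (2.2) with $n=0$ gives $\log T_u=\log f+O_q(1)$, and likewise for each $u^N$. Taking $n=N+1$ instead gives
$$\log T_u\le\log|\operatorname{Im}M_N^-|+O_q(1)=\log T_{u^N}+O_q(1).$$
Cutting a bond is a rank two perturbation. So the counting functions of $J$ and $W(u)$ differ by at most $2$, and $\nu_{u^N}\le\nu_u+4$ outside $[-2,2]$. Thus (1) and (2) are equivalent to $Z_p(u)<\infty$, and $Z_p(u^N)\le Z_p(u)+C$.

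Conversely, the half-line matrices with parameters $u^N$ converge to $J$ in norm. Their eigenvalues converge, so Fatou's lemma gives (2). Their spectral measures converge weakly. By the semicontinuity of relative entropy [KS, Corollary 5.3], the integral in (1) is weakly upper semicontinuous in $\mu$. This gives (1). ∎

Each side of Theorem 1 forces $u_n\to0$. On the spectral side this is the Denisov–Rakhmanov theorem [D]: if (0) holds and $f>0$ a.e. on $[-2,2]$, then $a_n\to1$ and $b_n\to0$. In turn, $u_n\to0$ implies (0). After deleting finitely many rows and columns, **it remains to prove**, for $u_n\to0$ and $\|u\|_\infty\le\frac14$, that
$$u\in X_p\iff\sup_NZ_p(u^N)<\infty. \tag{2.4}$$

For finitely supported $u$, let $L(\zeta)=\det[(\zeta-W)(\zeta-W_0)^{-1}]$. If $u$ vanishes on $(-\infty,k]$, Gaussian elimination towards the site $k$ gives
$$L=\frac1{sG_{kk}}\prod_{n>k}\frac z{M_n^+}. \tag{2.5}$$
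With (2.1) and (2.2), this gives $|L|^2T_u=\prod a_n^2$ on $(-2,2)$.

**Proposition 2.2.** *For finitely supported $u$ and nonreal $\zeta$,*
$$F(\zeta;u):=\int\frac{d\sigma_u(x)}{\zeta-x}=-s\log L-2z\sum\log a_n-\sum b_n. \tag{2.6}$$

*Proof.* By Krein's formula, $\log L=-\int\xi(t)(\zeta-t)^{-1}dt$. Here the spectral shift function $\xi$ is bounded, has compact support, and equals $\pm\nu_u$ for $\pm t>2$. The right side of (2.6) is $O(1/\zeta)$ at infinity, so it lies in $H^2$ of the upper half-plane. Its imaginary part on $\mathbb R$ is $-\pi|y|^{1/2}\nu_u$. ∎

The coefficient of $1/\zeta$ in (2.6) is the Killip–Simon sum rule
$$H(u):=\sigma_u(\mathbb R)=\sum_n\big(\tfrac12b_n^2+a_n^2-1-2\log a_n\big). \tag{2.7}$$
On $\mathcal U$ we have $Z_2=H\asymp\|u\|_2^2$, which proves (2.4) for $p=2$. We also need the whole-line $C_0$ sum rule [KS, Theorem 10.8]. With $E_j=\beta_j+\beta_j^{-1}$, $|\beta_j|>1$, now denoting the eigenvalues of $W$, it reads
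$$Z_1(u)=2\sum_j\log|\beta_j|-\sum_n\log a_n. \tag{2.8}$$
Finally, differentiating (2.6) gives, for $v=(v',v'')$,
$$\frac{\partial F}{\partial b_n}=sG_{nn}-1,\qquad a_n\frac{\partial F}{\partial a_n}=s(2a_nG_{n,n+1}+1)-\zeta, \tag{2.9}$$
$$\frac{d^2}{dt^2}F(\zeta;u+tv)\Big|_{t=0}=s\operatorname{Tr}(G\hat vG\hat v)+2z\sum_n(v_n''/a_n)^2. \tag{2.10}$$

## 3. Green's function bounds and the removal of large entries

Fix an even integer $m\ge2$. For $0<\kappa\le1$, let
$$A_\kappa=\frac{y^m}{y^m+\kappa^{2m}},\qquad\Lambda_\kappa(u)=\int A_\kappa\,d\sigma_u,\qquad P_\kappa(u)=\int(1-A_\kappa)\,d\sigma_u .$$
Both functionals are nonnegative, and $\Lambda_\kappa+P_\kappa=H$. Partial fractions give
$$P_\kappa(u)=\sum_\zeta c_\zeta F(\zeta;u), \tag{3.1}$$
summed over the $2m$ roots of $y^m=-\kappa^{2m}$. At these roots $|s|=\kappa$, and $|c_\zeta|$, $|\operatorname{Im}\zeta|$ and $\min_\pm|\zeta\mp2|$ are all $\asymp\kappa^2$.

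Suppose $u\in\mathcal U$ is written as $u=w+\nabla r$, where $r=0$ is allowed. Put $\rho=|w|+|r|^2$, and let $\rho^*$ be its centered Hardy–Littlewood maximal function.

**Lemma 3.1.** *For $\phi\in\ell^2$,*
$$|\langle\phi,\hat u\phi\rangle|\le\tfrac12\|\nabla\phi\|_2^2+C\sum_k(\rho_{k-1}+\rho_k+\rho_{k+1})|\phi_k|^2 .$$

*Proof.* The form equals $\sum u_k\cdot\Phi_k$, where $\Phi_k=(|\phi_k|^2,2\operatorname{Re}\bar\phi_k\phi_{k+1})$. The part with $w$ is immediate. The part with $r$ is $-\sum r_{k+1}\cdot(\nabla\Phi)_k$, and
$$|(\nabla\Phi)_k|\le C(|\phi_k|+|\phi_{k+1}|)(|(\nabla\phi)_k|+|(\nabla\phi)_{k+1}|).$$
Now apply the Schwarz inequality. ∎

We will use $\langle\phi,(2-W_0)\phi\rangle=\|\nabla\phi\|_2^2$ and the localization identity, valid for real bounded $\chi$,
$$\langle\chi\psi,W\chi\psi\rangle=\operatorname{Re}\langle\chi^2\psi,W\psi\rangle-\sum_ka_k(\nabla\chi)_k^2\operatorname{Re}(\bar\psi_k\psi_{k+1}). \tag{3.2}$$
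Conjugation by $(-1)^n$ takes $W(b,\alpha)$ to $-W(-b,\alpha)$. It exchanges the two band edges and reflects $\sigma_u$.

**Lemma 3.2.** *At each root $\zeta$ in* (3.1),
$$\kappa^2\|G\delta_n\|_2^2+|G_{nn}|+|G_{n,n+1}|\le C\kappa^{-2}\big(\kappa+\sqrt{\rho_n^*}\big).$$

*Proof.* By symmetry, assume $|\zeta-2|\le C\kappa^2$. Let $\psi=G\delta_n$. Then $|\operatorname{Im}\zeta|\,\|\psi\|_2^2=|\operatorname{Im}\psi_n|$, so $\kappa^2\|\psi\|_2^2\le C|\psi_n|$.

Put $\lambda=\kappa+\sqrt{\rho_n^*}$ and $\ell=\lfloor c_0/\lambda\rfloor$, where $c_0$ is a small constant. If $\ell<4$, the bound $\|G\|\le C\kappa^{-2}$ suffices. Otherwise, let $\phi$ be supported in $|k-n|<\ell$. Then $\|\phi\|_\infty^2\le\ell\|\nabla\phi\|_2^2$, so the sum in Lemma 3.1 is at most $9c_0^2\|\nabla\phi\|_2^2$. For small $c_0$, therefore,
$$\langle\phi,(2-W)\phi\rangle\ge\tfrac14\|\nabla\phi\|_2^2 .$$
Take $\phi=\chi\psi$, where $0\le\chi\le1$, $\chi_n=\chi_{n+1}=1$ and $|\nabla\chi|\le C/\ell$. Since $(2-W)\psi=\delta_n+(2-\zeta)\psi$, (3.2) gives
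$$\tfrac14\|\nabla\phi\|_2^2\le|\psi_n|+C\lambda^2\|\psi\|_2^2\le C\lambda^2\kappa^{-2}|\psi_n| .$$
Hence $\max(|\psi_n|,|\psi_{n+1}|)^2\le\ell\|\nabla\phi\|_2^2\le C\lambda\kappa^{-2}|\psi_n|$, and the lemma follows. ∎

We have $|\operatorname{Tr}(G\hat vG\hat v)|\le\|G\hat v\|_{\rm HS}^2\le C\sum|v_n|^2(\|G\delta_n\|_2^2+\|G\delta_{n+1}\|_2^2)$. So (2.9), (2.10), (3.1) and Lemma 3.2 bound the derivatives of $P_\kappa$ in the direction $v$:
$$|P_\kappa'(u)[v]|\le C\sum_n|v_n|\,\kappa\big(\kappa+\sqrt{\rho_n^*}\big), \tag{3.3}$$
$$|P_\kappa''(u)[v]|\le C\sum_n|v_n|^2\big(1+\kappa^{-1}\sqrt{\rho_n^*}\big). \tag{3.4}$$

**Proposition 3.3.** *Let $u\in\mathcal U$ and $t>0$. Put $e=u1_{\{|u|>t\kappa^2\}}$ and $g=u-e$. Then*
$$|\Lambda_\kappa(u)-\Lambda_\kappa(g)-H(e)|\le C(t^{-1}+t^{-1/2})\|e\|_2^2. \tag{3.5}$$
*In particular, there is a constant $t_0\ge1$ such that*
$$\sum_{|u_n|>t_0\kappa^2}|u_n|^2\le C\Lambda_\kappa(u). \tag{3.6}$$

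*Proof.* Since $H(u)=H(g)+H(e)$, the left side of (3.5) is $|P_\kappa(u)-P_\kappa(g)|$. Apply (3.3) along the segment from $g$ to $u$, with $r=0$ and $\rho^*\le t\kappa^2+|e|^*$. Where $e_n\ne0$ we have $\kappa^2\le|e_n|/t$. So the difference is at most
$$C\sum_n|e_n|\big(\kappa^2+t^{1/2}\kappa^2+\kappa\sqrt{|e|_n^*}\big)\le C(t^{-1}+t^{-1/2})\sum_n(|e|_n^*)^2 .$$
The maximal theorem gives (3.5). For (3.6), take $t$ large and use $\Lambda_\kappa(g)\ge0$ and $H(e)\asymp\|e\|_2^2$. ∎

## 4. Counting derivatives in the polynomial sum rules

This section establishes an upper bound for the sum rule with weight $y^m$, without computing that sum rule. Gagliardo–Nirenberg inequalities were used for a similar purpose on the unit circle in [BSZ], [Y1].

**Proposition 4.1.** *For $u\in\mathcal U$,*
$$\int y^m\,d\sigma_u\le C\big(\|\nabla^mu\|_2^2+\|u\|_{m+2}^{m+2}\big).$$

A *monomial* is a product $\varphi_n=\prod_{i=1}^j(\nabla^{l_i}v^i)_{n+k_i}$, where each $v^i$ is $b$ or $\alpha$. Its *weight* is $\sum(l_i+2)$; the empty product has weight zero. Let $\mathcal F_w$ be the span of the monomials of weight at least $w$. By the Leibniz rule, $\nabla$ takes a monomial of weight $w$ to a sum of monomials of weight $w+1$. Below, $\oint$ denotes the coefficient of $1/\zeta$ in the expansion at infinity.

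**Lemma 4.2.** *For every polynomial $R(\zeta)$, we have $\oint R\,y^msG_{nn}\in\mathcal F_{2m+2}$.*

*Proof.* Let $G_0=(\zeta-W_0)^{-1}$. Call an operator *negligible* if the Laurent coefficients of its $(n,n+k)$ entries lie in $\mathcal F_{2m+2}$ for each $k$. Such operators remain negligible after multiplication by $G_0\hat u$, and $G$ equals $\sum_{j\le m}(G_0\hat u)^jG_0$ up to a negligible operator.

Call $\varphi\,P(S)G_0^N$ a *term* if $\varphi$ is a monomial of weight $w$, and $P$ is a Laurent polynomial of degree at most $N-1$ divisible by $(S-S^{-1})^l$, where
$$2(N-1)-l\le w. \tag{4.1}$$
Thus $G_0$ is a term. Multiplying a term on the left by $G_0\hat u$ gives a sum of expressions $G_0\varphi P(S)G_0^N$ with $\deg P\le N$ and $2N-l\le w$. To these we apply
$$G_0\varphi=\varphi G_0+G_0\big[(\nabla\varphi)(S-S^{-1})+(S^{-1}\nabla^2\varphi)S^{-1}\big]G_0 .$$
The first summand produces a term. The others produce expressions of the same kind, with $(N,l,w)$ replaced by $(N+1,l+1,w+1)$ or $(N+1,l,w+2)$. The weight increases at each step. Hence $G$ is a finite linear combination of terms of weight $w\le2m+1$, plus a negligible operator.

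The diagonal entry of a term is $\varphi_n\int P(e^{i\theta})(\zeta-2\cos\theta)^{-N}\frac{d\theta}{2\pi}$. The even part of $P(e^{i\theta})$ is $q(2\cos\theta)$, where $\deg q\le N-1$ and $y^{\lceil l/2\rceil}$ divides $q$. Now $\int q(2\cos\theta)(\zeta-2\cos\theta)^{-1}\frac{d\theta}{2\pi}$ differs from $q(\zeta)/s$ by a polynomial of degree at most $N-2$. So the diagonal entry is
$$\varphi_n\,\frac{(-\partial_\zeta)^{N-1}}{(N-1)!}\,\frac{q(\zeta)}s=\varphi_n\,s^{-1}y^{\lceil l/2\rceil-(N-1)}\times(\text{a polynomial in }\zeta).$$
By (4.1), $N-1-\lceil l/2\rceil\le\lfloor w/2\rfloor\le m$. Multiplication by $Ry^ms$ therefore gives a polynomial, which contributes nothing to $\oint$. ∎

*Proof of Proposition 4.1.* Let $I(u)=\int y^md\sigma_u=\oint y^mF$ and $h_n=2a_nG_{n,n+1}+1$. By (2.9),
$$\gamma_n:=\frac{\partial I}{\partial b_n}=\oint y^msG_{nn},\qquad\eta_n:=a_n\frac{\partial I}{\partial a_n}=\oint y^msh_n .$$
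Both are polynomials in the entries of $u$, and $\gamma\in\mathcal F_{2m+2}$ by the lemma. The equation $((\zeta-W)G)_{nn}=1$ says that $h_n+h_{n-1}=2(\zeta-b_n)G_{nn}$. Hence $\eta_n+\eta_{n-1}\in\mathcal F_{2m+2}$. Since $2\eta_n=(\eta_n+\eta_{n-1})+(\nabla\eta)_{n-1}$, induction on the weight gives $\eta\in\mathcal F_{2m+2}$.

In the formula
$$I(u)=\int_0^1\sum_n\Big[b_n\gamma_n(tu)+\frac{\alpha_n}{1+t\alpha_n}\eta_n(tu)\Big]dt,$$
expand the fraction up to an error $O(|\alpha_n|^{m+2})$. It remains to bound $|\sum_n\varphi_n|$ by $C\mathcal N$, where $\mathcal N=\|\nabla^mu\|_2^2+\|u\|_{m+2}^{m+2}$ and $\varphi$ is a monomial with $j\ge2$ factors and weight at least $2m+4$.

If $j\ge m+2$, this is Hölder's inequality. Otherwise, write out surplus differences so that the weight is exactly $2m+4$. There are then at most $2m$ differences in all. After summation by parts, we may assume that no factor carries more than $m$.

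Let $q_l=(2m+4)/(l+2)$ for $0\le l\le m$. Thus $q_l\ge2$, and $1/q_l$ is affine in $l$. For a scalar sequence $v$ and $q\ge2$, summation by parts gives
$$\sum|\nabla v|^q\le C\sum_n|v_{n+1}|\,|(\nabla^2v)_n|\,\big(|(\nabla v)_n|+|(\nabla v)_{n+1}|\big)^{q-2}.$$
By Hölder's inequality, $\|\nabla^lv\|_{q_l}^2\le C\|\nabla^{l-1}v\|_{q_{l-1}}\|\nabla^{l+1}v\|_{q_{l+1}}$ for $0<l<m$. This logarithmic convexity yields $\|\nabla^lu\|_{q_l}\le C\mathcal N^{1/q_l}$. Since $\sum_i1/q_{l_i}=1$, one more use of Hölder's inequality finishes the proof. ∎

## 5. The case $p>2$

The inequality that takes the place of a sum rule is the following.

**Theorem 5.1.** *For $p>2$ and $u\in\mathcal U$,*
$$Z_p(u)\asymp\|u\|_p^p+\||\nabla|^{p-2}u\|_2^2 .$$

We compare $\Lambda_\kappa$ with its quadratic part $Q_\kappa(v)=\frac12\Lambda_\kappa''(0)[v]$. Write $\tilde v(\xi)=\sum v_ne^{in\xi}$.

**Lemma 5.2.** *For finitely supported $v$,*
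$$Q_\kappa(v)\asymp\int_{-\pi}^\pi\min(1,|\xi|/\kappa)^{2m}|\tilde v(\xi)|^2\,d\xi. \tag{5.1}$$
*If $u\in\mathcal U$ and $\|u\|_\infty\le\varepsilon\kappa^2$ with $\varepsilon\le1$, then*
$$|\Lambda_\kappa''(u)[v]-2Q_\kappa(v)|\le C\varepsilon\|v\|_2^2. \tag{5.2}$$

*Proof.* Let $\psi$ be the solution in (2.3) for the perturbation $tv$, where $v=(v',v'')$. Its Wronskian with $e^{in\theta}$ gives, uniformly in $\theta\in(0,\pi)$,
$$2|B|\sin\theta=\Big|t\sum_ne^{in\theta}(\hat v\psi)_n\Big|=|t|\,\big|\tilde v'(2\theta)+2e^{i\theta}\tilde v''(2\theta)\big|+O(t^2).$$
There are boundedly many eigenvalues, all within $O(t)$ of $\pm2$, and they contribute $o(t^2)$ to $\Lambda_\kappa(tv)$. By dominated convergence,
$$Q_\kappa(v)=\frac1{2\pi}\int_0^\pi A_\kappa(2\cos\theta)\,\big|\tilde v'(2\theta)+2e^{i\theta}\tilde v''(2\theta)\big|^2d\theta .$$
The cross term is odd under $\theta\mapsto\pi-\theta$, and $y=4\sin^2(\xi/2)$ for $\xi=2\theta$. This proves (5.1).

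For (5.2), use (2.7), (2.10) and (3.1). Since $G-G_0=G\hat uG_0$, we have $\|(G-G_0)\hat v\|_{\rm HS}\le C\varepsilon\|G_0\hat v\|_{\rm HS}$. By Lemma 3.2, $\|G_0\hat v\|_{\rm HS}^2\le C\kappa^{-3}\|v\|_2^2$. ∎

**Proposition 5.3.** *Let $N_\kappa(u)=\sum_n|u_n|^2\min(1,|u_n|/\kappa^2)^m$. For small $\eta>0$, there is a $C_\eta$ such that, for $u\in\mathcal U$ and $0<\kappa\le1$,*
$$\tfrac12Q_\kappa(u)-C\mathcal R\le\Lambda_\kappa(u)\le2Q_\kappa(u)+C\mathcal R,\qquad\mathcal R=\eta^mQ_{\eta\kappa}(u)+C_\eta N_\kappa(u).$$
*The constant $C$ does not depend on $\eta$.*

*Proof.* Let $g=u1_{\{|u|\le\eta^m\kappa^2\}}$. Then $\|u-g\|_2^2\le\eta^{-m^2}N_\kappa(u)$. By (3.5), $|\Lambda_\kappa(u)-\Lambda_\kappa(g)|\le\mathcal R$ if $C_\eta$ is large.

Next we smooth $g$. Let $h=\lceil1/(\eta\kappa)\rceil$, and put
$$T_h=h^{-1}(1+S+\dots+S^{h-1}),\qquad\Pi=1-(1-T_h^m)^m,\qquad v=\Pi g,\qquad d=g-v .$$
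The operator $\Pi$ has norm at most $C$ on every $\ell^q$. Its symbol satisfies $|1-\Pi|\le C\min(1,h|\xi|)^m$ and $|\Pi|\le C\min(1,1/h|\xi|)^m$. By (5.1),
$$\|d\|_2^2+(\eta\kappa)^{-2m}\|\nabla^mv\|_2^2\le CQ_{\eta\kappa}(g)\le C\eta^{-m}\mathcal R .$$
Also $\|v\|_{m+2}^{m+2}\le C\kappa^{2m}N_\kappa(u)$ and $\|v\|_\infty+\|d\|_\infty\le C\eta^m\kappa^2\le\frac12$. Since $A_\kappa\le\kappa^{-2m}y^m$, Proposition 4.1 and (5.1) give
$$\Lambda_\kappa(v)+Q_\kappa(v)\le C\eta^m\mathcal R .$$

Consider $\varphi(\tau)=\Lambda_\kappa(v+\tau d)$ for $|\tau|\le1$. By (5.2), $\varphi''=2Q_\kappa(d)+O(\mathcal R)$ and $|\varphi''|\le C\|d\|_2^2$. Because $\varphi(\pm\eta^m)\ge0$, Taylor's formula gives
$$|\varphi'(0)|\le\eta^{-m}\varphi(0)+C\eta^m\|d\|_2^2\le C\mathcal R .$$
Hence $\Lambda_\kappa(g)=\varphi(1)=Q_\kappa(d)+O(\mathcal R)$. Finally, $u-d=v+(u-g)$, so $Q_\kappa(u-d)\le C\mathcal R$. The result follows because $Q_\kappa$ is a nonnegative quadratic form. ∎

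*Proof of Theorem 5.1.* Choose an even $m>2p-4$, and write $\langle\Phi_\kappa\rangle=\int_0^1\Phi_\kappa\,\kappa^{2p-5}d\kappa$. For $|y|\le12$ we have $\langle A_\kappa\rangle\asymp|y|^{p-2}$. This and two similar integrals give
$$\langle\Lambda_\kappa(u)\rangle\asymp Z_p(u),\qquad\langle Q_\kappa(u)\rangle\asymp\||\nabla|^{p-2}u\|_2^2,\qquad\langle N_\kappa(u)\rangle\asymp\|u\|_p^p .$$
All these are finite. Integrating (3.6) gives $\|u\|_p^p\le CZ_p(u)$. A change of variable gives
$$\langle\eta^mQ_{\eta\kappa}(u)\rangle\le\eta^{m-2p+4}\langle Q_\kappa(u)\rangle .$$
Fix $\eta$ so small that $C\eta^{m-2p+4}\le\frac14$, and integrate Proposition 5.3. The upper bound there gives the upper bound on $Z_p$. The lower bound gives $\langle Q_\kappa(u)\rangle\le CZ_p(u)+C\|u\|_p^p\le CZ_p(u)$. ∎

*Proof of Theorem 1 for $p>2$.* By Theorem 5.1, either side of (2.4) implies $u\in\ell^p$. Put $\gamma=p-2$. The kernel of $|\nabla|^\gamma$ is $O(|k|^{-1-\gamma})$. By Hölder's inequality,
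$$\big|\big(|\nabla|^\gamma u^N-1_{(-\infty,N]}|\nabla|^\gamma u\big)_n\big|\le C\|u\|_p\,(1+|n-N|)^{-\gamma-1/p}.$$
Since $\gamma+\frac1p>\frac12$, this is bounded in $\ell^2$ uniformly in $N$. Hence $|\nabla|^\gamma u\in\ell^2$ if and only if $\sup_N\||\nabla|^\gamma u^N\|_2<\infty$. Now (2.4) follows from Theorem 5.1. For integer $\gamma$ the same argument applies to $\nabla^\gamma$, which proves Remark 2. ∎

## 6. Pushing eigenvalues back towards the band

For $p<2$, the relevant quantity on the coefficient side is
$$K_\kappa(u)=\inf\big\{\|v\|_2^2+\kappa^2\|w\|_1+\kappa^2\|r\|_2^2:\ u=v+w+\nabla r\big\}.$$
Here we bound it by spectral data.

**Theorem 6.1.** *For $u\in\mathcal U$ with $\|u\|_\infty\le\frac14$ and $0<\kappa\le1$,*
$$K_\kappa(u)\le C\Sigma_\kappa,\qquad\Sigma_\kappa:=\int\min(1,\kappa^2/|y|)\,d\sigma_u .$$

We first remove the eigenvalues above $2+C\kappa^2$.

**Lemma 6.2.** *For such $u$ and $\kappa$, there is a finitely supported sequence $0\le U\le C$ with*
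$$W-U\le2+C_1\kappa^2,\qquad\|U\|_1\le C\sum_{E_j>2+\kappa^2}(E_j-2)^{1/2}.$$

*Proof.* For a dyadic interval $I\subset\mathbb Z$, let $\hat I$ be its parent and let $3I$, $9I$ be its concentric dilates. Call $I$ *heavy* if the restriction of $W$ to $9I$ has an eigenvalue above $2+|I|^{-2}$. No single point is heavy, since $\|W\|<3$. Let $\ell_0$ be the largest power of two not exceeding $1/\kappa$. The maximal non-heavy dyadic intervals of length at most $\ell_0$ form a partition $\mathcal I$ of $\mathbb Z$. Those shorter than $\ell_0$ have heavy parents.

Suppose $I,I'\in\mathcal I$, that $3I$ meets $3I'$, and that $|I'|\le|I|/8$. Then $9\hat I'\subset9I$ and $\hat I'$ is heavy, so $I$ is heavy. This is impossible. Hence overlapping intervals $3I$ have comparable lengths, and the overlap is bounded.

Normalize the functions $(1-\operatorname{dist}(\cdot,I)/|I|)_+$ to obtain $\chi_I$ with $\sum\chi_I^2=1$. Then $|\nabla\chi_I|\le C/|I|$. Summing (3.2) over $\mathcal I$ gives
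$$W\le2+C\sum_{I\in\mathcal I}|I|^{-2}1_{3I}.$$
The intervals of length $\ell_0$ contribute at most $C_1\kappa^2$. Let $U$ be the rest of the sum.

Suppose $\mathcal I$ has $n_\ell$ members of length $\ell<\ell_0$. We can select $n_\ell/C$ of them whose sets $9\hat I$ are disjoint and nonadjacent. By the min-max principle, $W$ has that many eigenvalues above $2+(2\ell)^{-2}\ge2+\kappa^2$. So $U$ has finite support, and
$$\|U\|_1\le C\sum_{\ell<\ell_0}\ell^{-1}\,\#\{j:E_j-2>(2\ell)^{-2}\}\le C\sum_{E_j>2+\kappa^2}(E_j-2)^{1/2},$$
where $\ell$ runs over powers of two. ∎

*Proof of Theorem 6.1.* An eigenvalue $E_j>2+\kappa^2$ contributes at least $c\kappa^2(E_j-2)^{1/2}$ to $\Sigma_\kappa$. So $\|U\|_1\le C\kappa^{-2}\Sigma_\kappa$.

*Step 1.* Let $\beta$ be a smooth probability density on $[2+2C_1\kappa^2,\,2+3C_1\kappa^2]$, obtained by rescaling a fixed one. Its Hilbert transform is $O((\kappa^2+|x-2|)^{-1})$. Averaging $\operatorname{Re}F(E+i0;u)$ against $\beta$ in (2.6), we find a point $E$ in this interval with
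$$-s\log|L(E)|-2z\sum\log a_n-\sum b_n\le C\kappa^{-2}\Sigma_\kappa. \tag{6.1}$$
From now on, $s$ and $z$ are evaluated at $E$. Thus $c\le z<1$ and $z^{-1}-z=s\le C\kappa$.

*Step 2.* Let $W'=W-2U$, with diagonal $b'=b-2U$ and determinant $L'$. Then $E-W'\ge U+C_1\kappa^2$. So $L'(E)>0$ and $0\le U^{1/2}(E-W')^{-1}U^{1/2}\le1$. It follows that
$$|L(E)|/L'(E)=\big|\det\big(1-2U^{1/2}(E-W')^{-1}U^{1/2}\big)\big|\le1 .$$
With (6.1) and the bound on $\|U\|_1$, this gives
$$F':=-s\log L'(E)-2z\sum\log a_n-\sum b_n'\le C\kappa^{-2}\Sigma_\kappa .$$

*Step 3.* Let $M_n^+>0$ now refer to $W'$ at $E$. Put $X_n=a_n^2M_{n+1}^+/z$ and $Y_n=z/M_{n+1}^+$. These equal $1$ for large $n$ and tend to $1$ exponentially as $n\to-\infty$. By (2.1), and by (2.5) with $k\to-\infty$,
$$X_nY_n=a_n^2,\qquad E-b_n'=zX_n+z^{-1}Y_{n-1},\qquad\prod Y_n=L'(E). \tag{6.2}$$
Substituting these relations into $F'$ gives
$$F'=\sum_nz\,(X_n-1-\log X_n)+\sum_nz^{-1}(Y_n-1-\log Y_n).$$
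By (6.2), $X$ and $Y$ are bounded above by a constant. Hence $\phi=X-1$ and $\psi=Y-1$ obey $\|\phi\|_2^2+\|\psi\|_2^2\le C\kappa^{-2}\Sigma_\kappa$.

*Step 4.* By (6.2), $b_n=2U_n-z\phi_n-z^{-1}\psi_{n-1}$ and $2\alpha_n=\phi_n+\psi_n+O(\phi_n^2+\psi_n^2)$. Therefore
$$2\alpha_n+b_n=\big[(1-z)\phi_n+(1-z^{-1})\psi_{n-1}\big]+\big[2U_n+O(\phi_n^2+\psi_n^2)\big]+\big[\psi_n-\psi_{n-1}\big].$$
Taking the brackets as $v$, $w$ and $\nabla r$ gives $K_\kappa(2\alpha+b)\le C\Sigma_\kappa$. The other band edge gives the same bound for $2\alpha-b$, and hence for $u$. ∎

## 7. The case $1\le p<2$

In this section $m=2$. We begin with the inequalities opposite to Theorem 6.1. The first is essentially in [DHS].

**Lemma 7.1.** *If $u\in\mathcal U$ and $u=w+\nabla r$, then $Z_1(u)\le C(\|w\|_1+\|r\|_2^2)$.*

*Proof.* By Lemma 3.1, $W-2\le\frac12(W_0+V-2)$ for a diagonal $V\ge0$ with $\|V\|_1\le C\|\rho\|_1$. Hundertmark and Simon [HS] proved that the eigenvalues of $W_0+V$ obey $\sum(E_j^2-4)^{1/2}\le\|V\|_1$. Using both band edges, we get $\sum\log|\beta_j|\le C\|\rho\|_1$.

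Next, $\sum u_n=\sum w_n$ and $\|u\|_2^2\le\frac12\|w\|_1+2\|u\|_2\|r\|_2$. Hence $|\sum\log a_n|\le C\|\rho\|_1$. Now apply (2.8). ∎

**Proposition 7.2.** *For $u\in\mathcal U$ with $\|u\|_\infty\le\frac14$, we have $P_\kappa(u)\le CK_\kappa(u)$.*

*Proof.* Let $u=v+w+\nabla r$. Cut off $v$, $w$ and $r$ far from the support of $u$, and put the small boundary terms into $w$. Then move the entries of $v$ exceeding $\kappa^2/8$ into $w$. At the cost of a constant factor, we may thus assume that $v$ has finite support and $\|v\|_\infty\le\kappa^2/8$.

Let $u_1=w+\nabla r$ and $\rho=|w|+|r|^2$. Then $u_1+tv\in\mathcal U$ for $|t|\le1$. Since $P_\kappa\ge0$,
$$P_\kappa(u)\le P_\kappa(u_1+v)+P_\kappa(u_1-v)\le2P_\kappa(u_1)+\sup_{|t|\le1}|P_\kappa''(u_1+tv)[v]| .$$
As $1-A_\kappa\le\kappa^2/|y|$, Lemma 7.1 gives $P_\kappa(u_1)\le C\kappa^2\|\rho\|_1$. Apply (3.4) with $w+tv$ in place of $w$, which increases $\rho^*$ by at most $\kappa^2$. The supremum is at most
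$$C\|v\|_2^2+C\kappa^3\sum_{\rho_n^*>\kappa^2}\sqrt{\rho_n^*}\le C\|v\|_2^2+C\kappa^2\|\rho\|_1 ,$$
by the weak type bound $\#\{n:\rho_n^*>\lambda\}\le C\|\rho\|_1/\lambda$. ∎

Let $1<p<2$, and again write $\langle\Phi_\kappa\rangle=\int_0^1\Phi_\kappa\kappa^{2p-5}d\kappa$. For $|y|\le12$, both $\langle1-A_\kappa\rangle$ and $\langle\min(1,\kappa^2/|y|)\rangle$ are $\asymp|y|^{p-2}$. So Theorem 6.1 and Proposition 7.2 give
$$Z_p(u)\asymp\langle K_\kappa(u)\rangle\qquad(u\in\mathcal U,\ \|u\|_\infty\le\tfrac14). \tag{7.1}$$
The right side is identified by real interpolation.

**Lemma 7.3.** *For $1<p<2$, a sequence $u$ lies in $X_p$ if and only if $\langle K_\kappa(u)\rangle<\infty$.*

*Proof.* If $u\in\ell^p$, put the entries with $|u_n|\le\kappa^2$ into $v$ and the rest into $w$. This gives $\langle K_\kappa(u)\rangle\le C\|u\|_p^p$. If $u=|\nabla|^{2-p}g$, put the frequencies $|\xi|\le\kappa$ into $v$ and the rest into $\nabla r$. This gives $\langle K_\kappa(u)\rangle\le C\|g\|_2^2$. Since $K_\kappa(u+u')\le2K_\kappa(u)+2K_\kappa(u')$, one direction follows.

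For the converse, let $\kappa_j=2^{-j}$ and choose nearly optimal decompositions $u=v_j+w_j+\nabla r_j$. Then $v_j\to0$ in $\ell^2$, and $u-v_0\in\ell^1+\nabla\ell^2\subset X_p$. It remains to treat $v_0=\sum_{j\ge0}d_j$, where $d_j=v_j-v_{j+1}$. We have $d_j=w_j'+\nabla r_j'$ with
$$\|d_j\|_2^2+\kappa_j^2\|w_j'\|_1+\kappa_j^2\|r_j'\|_2^2\le\varepsilon_j,\qquad\sum_j\kappa_j^{2p-4}\varepsilon_j<\infty .$$
Let $T=T_{2^j}$ be the averaging operator of Section 5. Split $d_j=e_j+g_j$, where
$$e_j=Tw_j'=Td_j-\nabla Tr_j',\qquad g_j=(1-T)d_j+\nabla Tr_j' .$$
The symbol of $T$ obeys $|\xi T|\le C\kappa_j$ and $|1-T|\le C\min(1,|\xi|/\kappa_j)$. Hence
$$\|e_j\|_2^2+\kappa_j^2\|e_j\|_1+\int\max(1,\kappa_j/|\xi|)^2|\tilde g_j|^2d\xi\le C\varepsilon_j .$$
Since $\sum_j\kappa_j^{4-2p}\min(1,|\xi|/\kappa_j)^2\le C|\xi|^{4-2p}$, the Schwarz inequality gives $\int|\xi|^{2p-4}|\sum\tilde g_j|^2d\xi<\infty$. That is, $\sum g_j\in|\nabla|^{2-p}\ell^2$.

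Finally, $\Theta=\sum_j\kappa_j^{2p-4}(|e_j|^2+\kappa_j^2|e_j|)$ lies in $\ell^1$. Pointwise,
$$\sum_j|e_j|\le\sum_j\min\big(\kappa_j^{2-p}\Theta^{1/2},\ \kappa_j^{2-2p}\Theta\big)\le C\Theta^{1/p}.$$
So $\sum e_j\in\ell^p$. ∎

*Proof of Theorem 1 for $1\le p<2$.* Truncation acts on differences by
$$1_{(-\infty,N]}\nabla r=\nabla(1_{(-\infty,N]}r)+r_{N+1}\delta_N,\qquad|r_{N+1}|\le1+\|r\|_2^2. \tag{7.2}$$
Thus $K_\kappa(u^N)\le2K_\kappa(u)+\kappa^2$. Passing to pointwise convergent subsequences of decompositions and using Fatou's lemma gives $K_\kappa(u)\le\liminf_NK_\kappa(u^N)$. For $1<p<2$ we have $\langle\kappa^2\rangle<\infty$, so (2.4) follows from (7.1) and Lemma 7.3.

Let $p=1$, and note that $|\nabla|\ell^2=\nabla\ell^2$. If $u\in X_1$, then (7.2) and Lemma 7.1 bound $Z_1(u^N)$. Conversely, Theorem 6.1 gives $K_\kappa(u)\le C\kappa^2\sup_NZ_1(u^N)$. If the supremum is finite, then $u=v_\kappa+w_\kappa+\nabla r_\kappa$, where $v_\kappa\to0$ as $\kappa\to0$ and $\|w_\kappa\|_1+\|r_\kappa\|_2^2$ stays bounded. A pointwise limit along a subsequence shows that $u\in X_1$. ∎

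## 8. Failure of linearity below $p=1$

*Proof of Theorem 2.* Consider a perturbation with $b_0=\beta$, $b_1=-\beta$, $a_0=a$, and all other parameters free. Its determinant is
$$L=\frac{z^{-2}-\beta^2-a^2}{z^{-2}-1}.$$
For $0<c\le\frac18$, let $e(c)$ be the case $\beta=c$, $a=\sqrt{1-c^2}$. Then $L\equiv1$. So there are no eigenvalues, $T\equiv1-c^2$, and $Z_p(e(c))\le Cc^2$. For the doubled perturbation $2e(c)$, we have $\beta^2+a^2=5-4\sqrt{1-c^2}\ge1+2c^2$. This produces an eigenvalue above $2+\frac12c^4$.

Put $c_j=\frac18j^{-1/(4p-2)}$. Since $0<4p-2<2$,
$$\sum c_j^2<\infty,\qquad\sum c_j^{4p-2}=\infty .$$
Let $u$ be the sum of the translates of $e(c_j)$ to rapidly increasing sites $n_j>0$, chosen below.

No partial sum has eigenvalues outside $[-2,2]$. Indeed, $W\psi=2\psi$ has a positive solution that is constant between the bumps and is multiplied by $((1-c_j)/(1+c_j))^{1/2}$ across the $j$th. Replacing $c_j$ by $-c_j$ handles the other edge.

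Let $u'$ be the sum of the first $j-1$ bumps, and add the $j$th at site $n$. Composing the scattering data (2.3) shows that the new transmission probability is
$$T_{u'}\,(1-c_j^2)\,\big|1+\varrho(\theta)e^{2in\theta}\big|^{-2},$$
where $\varrho$ does not depend on $n$ and $|\varrho|\le c_j$. Expand the logarithm and apply the Riemann–Lebesgue lemma. The new value of $Z_p$ tends to $Z_p(u')+Z_p(e(c_j))$ as $n\to\infty$. If the $n_j$ grow fast enough, all partial sums therefore have $Z_p\le1+C\sum c_j^2$. By Proposition 2.1, the corresponding $J$ obeys (0)–(2).

On the other hand, $W(2e(c_j))$ has a finitely supported trial vector with Rayleigh quotient above $2+\frac12c_j^4$. We may also require that the translated trial vectors have disjoint, nonadjacent supports in $n\ge1$, each meeting only its own bump. By the min-max principle, the $j$th eigenvalue of $J_0+2(J-J_0)$ above $2$ then exceeds $2+\frac12c_j^4$. So the sum in (2) diverges. ∎
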